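\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A characterization of the bidisc]{A characterization of the bidisc by Chern numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact complex surface whose universal covering is a bounded Runge domain in $\CC^2$ satisfies $c_1^2>2c_2$ unless that domain is the bidisc. No curvature condition and no regularity of the boundary are assumed. The proof rests on a criterion, valid in every dimension, for such a domain to have a symmetric factor.
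\end{abstract}

\maketitle

\section{Introduction}

A compact complex surface with ample canonical bundle satisfies $c_1^2\le 3c_2$, and equality identifies its universal covering as the unit ball (Yau~\cite{Yau}). The other bounded symmetric domain of dimension two, the bidisc $\DD^2$, has no such numerical description. Its compact quotients have $c_1^2=2c_2$, that is, signature zero, but so do some simply connected surfaces of general type (\cite{MT}). The known characterizations of the bidisc therefore use additional structure: a splitting of the tangent bundle or a special holomorphic tensor (\cite{Beauville,CF}), a Seiberg-Witten invariant for the reversed orientation (\cite{Leung,Kotschick}), or a realization as a domain which is convex, piecewise smooth or semialgebraic (\cite{Frankel89,Wong,OpenAI}). The inequality $c_1^2\ge 2c_2$ holds for nonpositively curved K\"ahler surfaces (Zheng~\cite{Zheng}), and Albanese, Di Cerbo and Lombardi~\cite{ADL} raise the question of its validity for aspherical surfaces. In this paper we show that the Chern numbers alone single out the bidisc among the bounded Runge domains which cover compact surfaces.

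\begin{theorem}\label{thm:main1}
Let $M$ be a compact complex surface whose universal covering is biholomorphic to a bounded Runge domain $\Omega\subset\CC^2$. Then
\[
c_1^2(M)\ge 2c_2(M),
\]
and equality holds if and only if $\Omega$ is biholomorphic to the bidisc.
\end{theorem}

Together with Yau's theorem, this gives $2\le c_1^2/c_2\le 3$ for these surfaces, and \emph{the two extreme values are taken exactly by the two bounded symmetric domains}.

A domain is \emph{Runge} if polynomials are dense in its space of holomorphic functions. A bounded domain covering a compact manifold is pseudoconvex. If it is also Runge, it contains the polynomial hull of each of its compact subsets (\cite[Theorem~2.7.3]{Hormander}). Hence, in linear coordinates $(z,w)\in\CC\times\CC^{n-1}$,
\begin{equation}\tag{S}\label{S}
\text{every connected component of every slice $\Omega\cap\{w=c\}$ is simply connected.}
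\end{equation}
We use only \eqref{S}, for a single choice of coordinates, and Theorem~\ref{thm:main1} holds under this weaker assumption. The class contains non-symmetric domains: the universal covering of a Kodaira fibration is a Bers fiber space (\cite{Bers,Griffiths}), which satisfies \eqref{S} by construction.

\medskip

Theorem~\ref{thm:main1} comes from a result in arbitrary dimension. Let $\Omega\subset\CC^n$ be a bounded domain which is the universal covering of a compact manifold. Let $\omega=\sqrt{-1}\,g_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta$ be its K\"ahler-Einstein metric with Ricci curvature $-1$, and let $\varphi=\log\det(g_{\alpha\bar\beta})$ be the canonical potential. With $dV$ the Lebesgue measure, put
\[
A^2_s(\Omega)=\Big\{f\in\mathcal O(\Omega):\int_\Omega|f|^2e^{(1-s)\varphi}\,dV<\infty\Big\},
\qquad
s(\Omega)=\inf\{s:A^2_s(\Omega)\neq0\}.
\]
Thus $A^2_s$ is the space of $L^2$ holomorphic sections of the $s$-th power of the canonical bundle, and $s(\Omega)$ is a biholomorphic invariant. It equals $n/(n+1)$ for the ball and $1/2$ for the polydisc.

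\begin{theorem}\label{thm:main2}
Let $\Omega\subset\CC^n$ be a bounded simply connected domain which covers a compact complex manifold and satisfies \eqref{S}. Then $s(\Omega)\ge 1/2$. If $s(\Omega)=1/2$, then $\Omega\cong\DD^k\times Z$, where $k\ge1$ and $\Aut(Z)$ is discrete.
\end{theorem}

Choi, Lee and Seo~\cite{CLS} characterized the ball by \emph{assuming} that the K\"ahler-Einstein metric has a potential whose gradient length is the minimal constant. Such a potential yields a complete holomorphic vector field (\cite{Lee,CL}), and the Nadel-Frankel theorem (\cite{Nadel,Frankel95}) then applies. We follow this outline, but no special potential is assumed. The $L^2$ index theorem supplies holomorphic sections, and these define potentials of the Poincar\'e metrics of the slices. Two opposite integral inequalities force the gradient lengths of these potentials to be almost constant. Write $\lambda|dz|$ for the Poincar\'e metric of curvature $-1$ on the components of the slices.

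\begin{theorem}\label{thm:main3}
Let $\Omega$ be as in Theorem~\ref{thm:main2}. Suppose that for every $\varepsilon>0$ there is a holomorphic function $F\not\equiv0$ on $\Omega$ with
\begin{equation}\label{eq:hardy}
\int_\Omega|F|\,\lambda\, e^{-\varepsilon\varphi}\,dV<\infty .
\end{equation}
Then $\Omega\cong D\times Z$, where $D$ is a bounded symmetric domain of positive dimension and $\Aut(Z)$ is discrete.
\end{theorem}

Every convex domain covering a compact manifold satisfies \eqref{eq:hardy} with $F=1$ (Remark~\ref{rem:convex}). So for domains which are not products, Theorem~\ref{thm:main3} contains Frankel's theorem \cite{Frankel89}. Condition \eqref{eq:hardy} is in the spirit of Bowen's rigidity theorem for quasi-circles of dimension one \cite{Bowen}. Two further ideas are borrowed: rescaling by automorphisms, as in \cite{Frankel89,Lee}, and the fact that a potential of the Poincar\'e metric with constant gradient length determines a half-plane model (Choi, Lee and Yoo~\cite{CLY}).

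Two questions are not settled here. We have not been able to remove \eqref{S}, and for $n\ge3$ we do not show that the factor $Z$ in Theorem~\ref{thm:main2} is a point.

\medskip

Section~\ref{sec:2} constructs a complete holomorphic vector field from \eqref{eq:hardy}. The three theorems are deduced from this in Section~\ref{sec:3}.

\section{Potentials on slices and a complete holomorphic vector field}\label{sec:2}

In this section $\Omega\subset\CC^n$ is a bounded simply connected domain satisfying \eqref{S}, and $\Gamma\subset\Aut(\Omega)$ acts freely and properly discontinuously with compact quotient $M$. The Bergman metric shows that $K_M$ is ample, so $\omega$ exists by the theorem of Aubin and Yau. Fix an exhaustion of $\Omega$ by compact sets $K_1\subset K_2\subset\cdots$, each in the interior of the next, such that $K_1$ has interior points and $\Gamma K_1=\Omega$. The constants $C$ and $C_j$ depend only on these data and on $j$.

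\subsection{The Poincar\'e metric of the leaves}

If $J_\gamma$ denotes the Jacobian determinant of $\gamma\in\Gamma$, then
\begin{equation}\label{eq:cocycle}
\varphi\circ\gamma+\log|J_\gamma|^2=\varphi .
\end{equation}
By the Cauchy estimates, the derivatives of all $\gamma\in\Gamma$ are uniformly bounded on each $K_j$. In particular $\varphi$ is bounded below on $\Omega$. Moving $f(0)$ into $K_1$, we also obtain a constant $C_0$ with
\begin{equation}\label{eq:schwarz}
\|f'(0)\|_\omega\le C_0\qquad\text{for every holomorphic } f:\DD\to\Omega .
\end{equation}
Since $\omega$ is complete, $\Omega$ is \emph{taut}: a sequence of holomorphic maps from a plane domain to $\Omega$, whose values at one point stay in a compact set, has a subsequence converging to a map into $\Omega$. In particular $\Omega$ is pseudoconvex.

We call a component of a slice $\Omega\cap\{w=c\}$ a \emph{leaf}. Each leaf is biholomorphic to $\DD$, and $\lambda$ is upper semicontinuous on $\Omega$. For $\gamma\in\Gamma$, a \emph{$\gamma$-leaf} is the preimage of a leaf under $\gamma$. If $Y$ is a vector field tangent to the $\gamma$-leaves, $|Y|_P$ denotes its length in their Poincar\'e metrics, and $|Y|$ its Euclidean length. The holomorphic vector field
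\[
X_\gamma=J_\gamma\cdot(d\gamma)^{-1}\frac{\partial}{\partial z}
\]
is tangent to the $\gamma$-leaves, and $|X_\gamma|_P=|J_\gamma|\,(\lambda\circ\gamma)$. Its contraction with $dz\wedge dw^1\wedge\dots\wedge dw^{n-1}$ is the closed form $\gamma^*(dw^1\wedge\dots\wedge dw^{n-1})$, so $\dv X_\gamma=0$.

\begin{lemma}\label{lem:compare}
If $Y$ is a holomorphic vector field on $\Omega$ tangent to the $\gamma$-leaves, then
\[
|Y|\le C|Y|_P\ \text{ on }\Omega,\qquad |Y|_P\le C_j\sup_{K_{j+1}}|Y|\ \text{ on }K_j .
\]
Moreover, $\lambda\le Ce^{\varphi/2}$ on $\Omega$.
\end{lemma}

\begin{proof}
The first inequality is the Cauchy estimate for a uniformization of a $\gamma$-leaf. Let $\rho$ be the distance from $K_j$ to the complement of $K_{j+1}$, and let $m=\sup_{K_{j+1}}|Y|$. The integral curve of $Y$ through $x\in K_j$ exists for complex time $|t|<\rho/m$ and stays in a $\gamma$-leaf. The Schwarz lemma gives $|Y(x)|_P\le 2m/\rho$.

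The components of $X_\gamma$ are cofactors of $d\gamma$, so they are uniformly bounded on $K_2$. Thus $|J_\gamma|(\lambda\circ\gamma)\le C$ on $K_1$, and the last assertion follows from \eqref{eq:cocycle}.
\end{proof}

\subsection{Gradient length along a leaf}

Let $0<\varepsilon\le1$ and let $F\not\equiv0$ satisfy \eqref{eq:hardy}. Denote by $\nabla$, $\Delta$, $dA$ and $d(\cdot,\cdot)$ the gradient, Laplacian, area form and distance of the Poincar\'e metric of a leaf. Put
\[
u=\frac{|F|\,e^{-\varepsilon\varphi}}{\lambda},\qquad d\mu=|F|\,\lambda\,e^{-\varepsilon\varphi}\,dV=u\,dA\,dV(w).
\]
Then $\mu$ is a finite measure. Away from the zeros of $F$, the function $-2\log u$ is a potential of the Poincar\'e metric on each leaf, up to an error of order $\varepsilon$. Its gradient length is almost constant in the following sense.

\begin{proposition}\label{prop:gradient}
$\displaystyle\int_\Omega\big(|\nabla\log u|-1\big)^2\,d\mu\le C_0^2\,\varepsilon\,\mu(\Omega)$.
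\end{proposition}

\begin{proof}
By Fubini's theorem it suffices to prove the inequality on a leaf $L$ with $0<\int_Lu\,dA<\infty$. We have $\Delta\log\lambda=1$, and $0\le\Delta\varphi\le C_0^2$ by \eqref{eq:schwarz}. Put $\kappa=1+C_0^2\varepsilon$. For $\delta>0$, the smooth function $u_\delta=(|F|^2+\delta)^{1/2}e^{-\varepsilon\varphi}/\lambda$ therefore satisfies $\Delta\log u_\delta\ge-\kappa$.

Let $\chi$ be a cutoff function on $L$, and let $I=\int\chi^2|\nabla\log u_\delta|^2u_\delta\,dA$. Integration by parts gives
\[
I\le\kappa\int\chi^2u_\delta\,dA+2I^{1/2}\Big(\int|\nabla\chi|^2u_\delta\,dA\Big)^{1/2}.
\]
We solve for $I$ and let $\delta\to0$, using Fatou's lemma. Then we let $\chi$ increase to $1$ with $\sup|\nabla\chi|\to0$. This yields
\begin{equation}\label{eq:upper}
\int_L|\nabla\log u|^2\,u\,dA\le\kappa\int_Lu\,dA .
\end{equation}

Since $L$ is simply connected, the distance $r$ from one of its points satisfies $\Delta r=\coth r\ge1$. Hence $\int\chi u\,dA\le-\int\nabla(\chi u)\cdot\nabla r\,dA\le\int|\nabla(\chi u)|\,dA$, and in the limit
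\begin{equation}\label{eq:lower}
\int_L|\nabla\log u|\,u\,dA\ge\int_Lu\,dA .
\end{equation}
Expanding the square and using \eqref{eq:upper} and \eqref{eq:lower} proves the proposition.
\end{proof}

Inequality \eqref{eq:lower} is the essential use of \eqref{S}. For $x\in\Omega$ with $F(x)\neq0$, let $L_x$ be the leaf through $x$ and define
\[
b(x)=\frac1{u(x)}\int_{L_x}e^{-2d(x,y)}\big(|\nabla\log u|(y)-1\big)^2u(y)\,dA(y).
\]
This is a Borel function. Since $\int_{L}e^{-2d(x,y)}dA(x)=2\pi/3$ for $y\in L$, Fubini's theorem and Proposition~\ref{prop:gradient} give
\begin{equation}\label{eq:b}
\int_\Omega b\,d\mu\le C\varepsilon\,\mu(\Omega).
\end{equation}

\subsection{Rescaling}

As $\Omega$ is simply connected, we may choose a holomorphic logarithm of $J_\gamma$ and define
\[
F_\gamma=(F\circ\gamma)\,J_\gamma^{1+2\varepsilon},\qquad Y_\gamma=F_\gamma X_\gamma .
\]
It follows from \eqref{eq:cocycle} that
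\begin{equation}\label{eq:pullback}
\mu(\gamma E)=\int_E|Y_\gamma|_P\,e^{-\varepsilon\varphi}\,dV,\qquad
u\circ\gamma=\frac{|F_\gamma|\,e^{-\varepsilon\varphi}}{|X_\gamma|_P},
\end{equation}
for every Borel set $E\subset\Omega$. We will not control the factors $F_\gamma$ and $X_\gamma$ separately, but only their product. This is enough because the product determines $\nabla\log u$, as we now check.

Let $f:\DD\to\Omega$ uniformize a $\gamma$-leaf on which $F_\gamma\not\equiv 0$. Write $X_\gamma\circ f=\xi f'$, where $\xi$ is holomorphic without zeros, and put
\[
\eta=(F_\gamma\circ f)\,\xi,\qquad A=(F_\gamma\circ f)/\xi .
\]
The functions $\eta$ and $A$ have the same zeros, and $Y_\gamma\circ f=\eta f'$. Since $\dv X_\gamma=0$, we have $(\dv Y_\gamma)\circ f=\xi\,(F_\gamma\circ f)'$. Using $A=(F_\gamma\circ f)^2/\eta$, we obtain
\begin{equation}\label{eq:A}
u\circ\gamma\circ f=\tfrac12|A|\,(1-|t|^2)\,e^{-\varepsilon\varphi\circ f},
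\qquad
\frac{A'}{A}=\frac{2(\dv Y_\gamma)\circ f-\eta'}{\eta}.
\end{equation}

\begin{lemma}\label{lem:scaling}
Assume the hypothesis of Theorem~\ref{thm:main3}. There are $\varepsilon_k\to0$, functions $F_k$ satisfying \eqref{eq:hardy} with $\varepsilon=\varepsilon_k$, and $\gamma_k\in\Gamma$ with the following properties. Write $Y_k$, $u_k$, $b_k$ for the corresponding $Y_{\gamma_k}$, $u\circ\gamma_k$, $b\circ\gamma_k$.
\begin{enumerate}
\item $Y_k$ converges locally uniformly to a holomorphic vector field $Y\not\equiv0$ on $\Omega$.
\item For every $x$ with $Y(x)\ne0$ there are $x_k\to x$ such that $b_k(x_k)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\varepsilon$ and $F$, and let $\nu=(1+b/\varepsilon)\mu$. By \eqref{eq:b}, $\nu(\Omega)\le C\mu(\Omega)$. Let $m_j<\infty$ be the largest number of $\gamma\in\Gamma$ for which $\gamma K_j$ contains a given point. Then
\[
\sum_{\gamma\in\Gamma}\sum_{j\ge1}\frac{\nu(\gamma K_j)}{2^jm_j}\le\nu(\Omega)\le C\sum_{\gamma\in\Gamma}\mu(\gamma K_1).
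\]
So there is one $\gamma$ such that $\nu(\gamma K_j)\le C2^jm_j\,\mu(\gamma K_1)$ for all $j$. Multiplying $F$ by a constant, we arrange that $\mu(\gamma K_1)=1$. By \eqref{eq:pullback} and Lemma~\ref{lem:compare},
\[
\int_{K_j}\Big(1+\frac{b\circ\gamma}{\varepsilon}\Big)|Y_\gamma|\,dV\le C_j\quad\text{for all }j,
\qquad \sup_{K_2}|Y_\gamma|\ge C^{-1}.
\]
Apply this along a sequence $\varepsilon_k\to0$. The fields $Y_k$ are locally uniformly bounded by the mean value inequality, and a subsequence has a limit $Y\not\equiv0$. On compact subsets of $\{Y\neq0\}$ we have $b_k\to0$ in $L^1$, which gives (2).
\end{proof}

\subsection{The orbits of the limit}

Let $\Omega^*=\{Y\neq0\}$. On $\Omega^*\times\CC^*$, consider the holomorphic differential equation
\begin{equation}\label{eq:ode}
\psi'=\frac{Y(\psi)}{h},\qquad h'=2\,(\dv Y)(\psi).
\end{equation}

\begin{proposition}\label{prop:halfplane}
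Let $x\in\Omega^*$. The solution $(\psi_x,h_x)$ of \eqref{eq:ode} with initial value $(x,1)$ extends, with values in $\Omega^*\times\CC^*$, to an open half-plane $H_x\subset\CC$ containing $0$. The map $\psi_x$ does not extend across any point of $\partial H_x$ as a holomorphic map into $\Omega$.
\end{proposition}

\begin{proof}
Take $x_k\to x$ as in Lemma~\ref{lem:scaling}. Let $f_k:\DD\to\Omega$ uniformize the $\gamma_k$-leaf through $x_k$, with $f_k(0)=x_k$, and let $\eta_k,A_k$ be as in \eqref{eq:A}. By tautness we may assume that $f_k\to f:\DD\to\Omega$. Since $|Y_k|_P\circ f_k=2|\eta_k|/(1-|t|^2)$, Lemma~\ref{lem:compare} allows us to assume that $\eta_k\to\eta$ as well. Then $Y\circ f=\eta f'$, and so $\eta(0)\neq0$.

\medskip\noindent\textbf{The half-plane.}
On the connected set $\DD'=\{\eta\ne0\}$, formula \eqref{eq:A} gives the locally uniform convergence
\begin{equation}\label{eq:p}
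\frac{A_k'}{A_k}\longrightarrow 2p,\qquad 2p=\frac{2(\dv Y)\circ f-\eta'}{\eta}.
\end{equation}
Consequently $(u_k\circ f_k)/u_k(x_k)$ converges in $C^1_{\rm loc}(\DD')$ to a positive function $U$ with $\partial\log U/\partial t=p-\bar t/(1-|t|^2)$. Because $b_k(x_k)\to0$, the Poincar\'e gradient of $\log U$ has constant length $1$. In other words,
\[
\big|(1-|t|^2)\,p-\bar t\,\big|=1,\qquad\text{or equivalently}\qquad |p|=|1+tp| .
\]
Thus $p/(1+tp)$ is a constant of modulus one. After a rotation of $\DD$ we have $p=1/(1-t)$.

This function has no pole in $\DD$. Apply the argument principle to \eqref{eq:p} on circles in $\DD'$ centered at $0$. It shows that, for large $k$, neither $A_k$ nor $\eta_k$ vanishes on a given compact subset of $\DD$. By Hurwitz's theorem, $\eta$ has no zeros. The equation $f'=Y(f)/\eta$ and uniqueness of its solutions then show that $f(\DD)\subset\Omega^*$.

The variable $\zeta=t/\big(\eta(0)(1-t)\big)$ maps $\DD$ onto a half-plane $H_x$. Put $\psi_x(\zeta)=f(t)$ and $h_x(\zeta)=\eta\,d\zeta/dt$. Then $h_x(0)=1$, $Y\circ\psi_x=h_x\psi_x'$, and
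\[
\frac{dh_x}{d\zeta}=\eta'+2p\,\eta=2(\dv Y)\circ f .
\]
So $(\psi_x,h_x)$ solves \eqref{eq:ode} on $H_x$.

\medskip\noindent\textbf{Maximality.}
Suppose that $f$ extends, as a map into $\Omega$, across a point $t_0\in\partial\DD$. Then $\eta$ extends meromorphically. Moving $t_0$ slightly along $\partial\DD$, we may assume that $f$ and $\eta$ are holomorphic, and $\eta\neq0$, near the closure of a small disc $B$ centered at $t_0$.

Fix $t_1\in B\cap\DD$. For large $k$, the equation $\chi_k'=Y_k(\chi_k)/\eta$ with $\chi_k(t_1)=f_k(t_1)$ has a solution on $B$, because the limiting equation has the solution $f$. This solution stays in the $\gamma_k$-leaf $f_k(\DD)$. The maps $g_k=f_k^{-1}\circ\chi_k:B\to\DD$ satisfy $g_k(t_1)=t_1$ and $g_k'=(\eta_k\circ g_k)/\eta$. A subsequential limit $g:B\to\DD$ satisfies $g(t_1)=t_1$ and $g'=(\eta\circ g)/\eta$, so $g$ is the identity. This is impossible, since $t_0\notin\DD$.
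\end{proof}

We will use maximality in the following form.
\begin{equation}\tag{M}\label{M}
\begin{gathered}
\text{If $G\ni0$ is open and convex, and the germ of $\psi_x$ at $0$}\\
\text{extends to a holomorphic map $G\to\Omega$, then $G\subset H_x$.}
\end{gathered}
\end{equation}
Indeed, the extension agrees with $\psi_x$ on the connected set $G\cap H_x$, so $G$ cannot meet $\partial H_x$.

Call a holomorphic vector field $W$ on an open subset of $\Omega^*$ \emph{adapted} if
\[
W=Y/h,\qquad h\neq0,\qquad Yh=2h\dv Y .
\]
Adapted fields exist near every point of $\Omega^*$, since the equation for $h$ is linear. The integral curve $\chi_x$ of $W$ through $x$, together with $h\circ\chi_x$, solves \eqref{eq:ode}. Hence $\chi_x(t)=\psi_x(t/h(x))$, and $\chi_x$ continues maximally to the half-plane
\[
H^W_x=h(x)H_x=\big\{t:\RE\big(e^{-i\theta(x)}t\big)<a(x)\big\},\qquad a(x)>0 .
\]
The angle $\theta$ is defined modulo $2\pi$. It is constant along local orbits of $W$, because moving along an orbit translates the half-plane.

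\begin{lemma}\label{lem:theta}
The function $a$ is continuous, and $\theta$ is locally a pluriharmonic function.
\end{lemma}

\begin{proof}
Let $x_j\to x$. After passing to a subsequence, $H^W_{x_j}$ converges to a half-plane or to $\CC$; call the limit $H'$. Continuous dependence for \eqref{eq:ode} and \eqref{M} give $H'\supset H^W_x$. By tautness, a subsequence of $\chi_{x_j}$ converges to a map $H'\to\Omega$, so $H'\subset H^W_x$ by \eqref{M}. Thus $a$ and $e^{i\theta}$ are continuous.

Now restrict $a$ and $\theta$ to a small holomorphic disc $\tau\mapsto x(\tau)$. Let $E:\Omega\to\CC^N$ be a proper holomorphic embedding, and let $c(\tau)\in H^W_{x(\tau)}$ be holomorphic in $\tau$. The map
\[
(\tau,t)\longmapsto E\big(\chi_{x(\tau)}(c(\tau)+t)\big)
\]
is holomorphic. Its radius of convergence in $t$ is exactly the distance $a-\RE(e^{-i\theta}c)$ from $c$ to $\partial H^W_{x(\tau)}$. For if it were larger, the extension would take values in the closed submanifold $E(\Omega)$, contrary to maximality. This radius is continuous in $\tau$, so Hartogs' theorem shows that $-\log\big(a-\RE(e^{-i\theta}c)\big)$ is subharmonic.

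Let $v$ be harmonic with $|\theta-v|<\pi/2$. Take $c=-Re^{\kappa}$, where $\kappa$ is holomorphic with $\IM\kappa=v$, and let $R\to\infty$. We find that $-\log\cos(\theta-v)$ is subharmonic. On a disc where $\theta$ oscillates by less than $\pi/4$, let $\Theta$ be the harmonic function with the boundary values of $\theta$. The maximum principle with $v=\Theta\pm\pi/4$ gives $|\theta-\Theta\mp\pi/4|\le\pi/4$. Hence $\theta=\Theta$.
\end{proof}

\subsection{Construction of the vector field}

We first pass across the zero set of $Y$. There is an analytic set $\Sigma\subset\Omega$ of codimension at least two such that, near each zero of $Y$ outside $\Sigma$,
\[
Y=\tau^mY_1,\qquad m\ge1,\quad d\tau\ne0,\quad Y_1\neq0,
\]
with $\tau$ and $Y_1$ holomorphic.

\begin{lemma}\label{lem:divisor}
Every $x_0\in\Omega\setminus\Sigma$ has a neighborhood $O$ carrying a holomorphic vector field $W$ without zeros, such that $W$ is adapted on $O\cap\Omega^*$ and its angle $\theta$ has a branch which extends to a pluriharmonic function on $O$.
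\end{lemma}

\begin{proof}
For $x_0\in\Omega^*$ this is Lemma~\ref{lem:theta}. Let $Y(x_0)=0$. Below, $h_1$ denotes a local solution without zeros of $Y_1h_1=2h_1\dv Y_1$.

We claim that $Y_1$ is tangent to $\{\tau=0\}$. Suppose that it is transversal at some point. The function $h=\tau^{2m}h_1$ satisfies $Yh=2h\dv Y$, so $W=\tau^{-m}Y_1/h_1$ is adapted off $\{\tau=0\}$. On the local orbit of $Y_1$ through that point, the time of $W$ is $t=\sigma^{m+1}$, $|t|<\rho$, for a suitable coordinate $\sigma$ vanishing on $\{\tau=0\}$. Take a point $x$ of this orbit with time $t_0\neq0$. The half-plane $t_0+H^W_x$ contains $t_0$. It does not contain $0$, because $\chi_x$ takes values in $\Omega^*$. Its boundary therefore meets $\{|t|<\rho\}$ in a segment. But a branch of $\sigma=t^{1/(m+1)}$ continues across every point of that segment other than $0$. This contradicts maximality and proves the claim.

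We may now choose $\tau$ and $Y_1$ so that $Y_1\tau=0$. Then $h=\tau^mh_1$ satisfies $Yh=2h\dv Y$. The field $W=Y_1/h_1$ is holomorphic without zeros near $x_0$, and it is adapted off $\{\tau=0\}$. For some $\rho>0$, its flow from all points near $x_0$ exists for $|t|<\rho$. So $a\ge\rho$ near $x_0$, by \eqref{M}.

Suppose that $e^{i\alpha}$ is a limit value of $e^{i\theta(x)}$ as $x\to x_0$. By tautness, the integral curve of $W$ through $x_0$ then continues to a map from $\{\RE(e^{-i\alpha}t)<\rho\}$ into $\Omega$. If this happened for every $\alpha$, these continuations would form a nonconstant bounded entire curve. Hence $e^{i\theta}$ omits an arc near $x_0$. Thus $\theta$ has a bounded pluriharmonic branch off $\{\tau=0\}$, and this branch extends across $\{\tau=0\}$.
\end{proof}

\begin{theorem}\label{thm:field}
Under the hypothesis of Theorem~\ref{thm:main3}, there is a holomorphic vector field $V\not\equiv0$ on $\Omega$ whose real flow is complete.
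\end{theorem}

\begin{proof}
Take $O$, $W$ and $\theta$ as in Lemma~\ref{lem:divisor}, with $O$ a ball. Choose a holomorphic function $\kappa$ on $O$ with $\IM\kappa=\theta+\pi/2$. Since $\theta$ is constant along local orbits, $W\kappa=0$. So $V=e^\kappa W$ is again adapted on $O\cap\Omega^*$, and
\begin{equation}\label{eq:normalized}
H^V_x=e^{-\kappa(x)}H^W_x=\{t:\IM t>-a'(x)\}\quad\text{for some }a'(x)>0 .
\end{equation}
The ratio of two adapted fields satisfying \eqref{eq:normalized} is holomorphic and positive, hence locally constant. The set $\Omega\setminus\Sigma$ is simply connected, because $\Omega$ is and $\Sigma$ has codimension at least two. After multiplication by positive constants, the local fields therefore patch to a holomorphic vector field $V$ on $\Omega\setminus\Sigma$. It extends to $\Omega$ by Riemann's second extension theorem.

For $x\in\Omega^*$, the map $\chi_x:H^V_x\to\Omega^*$ is an integral curve of $V$ by the identity theorem, and $\RR\subset H^V_x$ by \eqref{eq:normalized}. Thus the real flow of $V$ is a one-parameter group of automorphisms of $\Omega^*$. Analytic sets are removable for $L^2$ holomorphic functions, so $\Omega^*$ and $\Omega$ have the same Bergman metric. It follows that $V+\overline V$ is a Killing field of the Bergman metric on $\Omega^*$, and by continuity on $\Omega$. This metric is complete on $\Omega$, since it descends to $M$. A Killing field of a complete metric is complete.
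\end{proof}

\section{Proofs of the main theorems}\label{sec:3}

\subsection{Proof of Theorem~\ref{thm:main3}}

Let $M$ be the compact manifold covered by $\Omega$. As $K_M$ is ample, the Nadel-Frankel theorem (\cite{Nadel}, \cite[Theorem~0.1]{Frankel95}) says that a finite covering of $M$ is a product $M_1\times M_2$, where the universal covering $D$ of $M_1$ is a bounded symmetric domain and the universal covering $Z$ of $M_2$ has discrete automorphism group. Either factor may be a point. By Theorem~\ref{thm:field}, $\Aut(\Omega)$ is not discrete, so $D$ is not a point. \qed

\begin{remark}\label{rem:convex}
Let $\delta$ be the Euclidean distance to $\partial\Omega$. Then $\lambda\le2/\delta$, and Lemma~\ref{lem:compare} gives $\lambda e^{-\varepsilon\varphi}\le C\delta^{2\varepsilon-1}$ for $0<\varepsilon\le1/2$. If $\Omega$ is convex, the right side is integrable. So \eqref{eq:hardy} holds with $F=1$.
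\end{remark}

\subsection{Proof of Theorem~\ref{thm:main2}}

The spaces $A^2_s(\Omega)$ increase with $s$, because $\varphi$ is bounded below. Suppose that $s(\Omega)\le1/2$. For each $\varepsilon>0$, choose a nonzero $f\in A^2_{1/2+\varepsilon}(\Omega)$. By Lemma~\ref{lem:compare},
\[
\int_\Omega|f^2|\,\lambda\,e^{-\varepsilon\varphi}\,dV\le C\int_\Omega|f|^2e^{(1/2-\varepsilon)\varphi}\,dV<\infty .
\]
Theorem~\ref{thm:main3} now gives $\Omega\cong D\times Z$ with $\dim D>0$.

Let $D_1$ be an irreducible factor of $D$ in its Harish-Chandra realization, and let $p$ be its genus. Recall that $p\ge2$, with equality only for the disc, and that
\begin{equation}\label{eq:wallach}
A^2_s(D_1)\neq0\iff s>1-1/p
\end{equation}
(see \cite{FK}). Choose a coordinate ball $B$ in the product of the remaining factors of $\Omega$. Let $\Phi:D_1\times B\to\Omega$ be the resulting open embedding, and let $J$ be its Jacobian. By uniqueness of the K\"ahler-Einstein metric, $\Phi^*\omega$ is a product metric. Hence
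\[
\varphi\circ\Phi+\log|J|^2=\varphi_1+\varphi_2,
\]
where $\varphi_1$ is the canonical potential of $D_1$ and $\varphi_2$ is a smooth function on $B$. For a nonzero $f\in A^2_s(\Omega)$, the holomorphic function $G=(f\circ\Phi)J^s$ satisfies
\[
\int_{D_1\times B}|G|^2e^{(1-s)(\varphi_1+\varphi_2)}\,dV\le\int_\Omega|f|^2e^{(1-s)\varphi}\,dV<\infty .
\]
By Fubini's theorem, $A^2_s(D_1)\neq0$. So \eqref{eq:wallach} gives $1-1/p\le s(\Omega)\le1/2$. Therefore $p=2$ and $s(\Omega)=1/2$. Since $D_1$ was an arbitrary irreducible factor, $D$ is a polydisc. \qed

\subsection{Proof of Theorem~\ref{thm:main1}}

We use the twisted form of Atiyah's $L^2$ index theorem (Atiyah~\cite{Atiyah}, Gromov~\cite[\S2.3]{Gromov}; see also \cite{AW}). Let $L$ be a hermitian holomorphic line bundle on the universal covering of a compact K\"ahler manifold $M$. Assume that its Chern form is the pullback of a closed form on $M$, with class $\ell\in H^2(M,\RR)$. Then the space of $L^2$ harmonic $(0,q)$-forms with values in $L$ has a finite von Neumann dimension $h^q\ge0$, which vanishes exactly when the space is zero, and
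\[
\sum_q(-1)^qh^q=\int_M\operatorname{td}(M)\,e^{\ell}.
\]

Let $L_s$ be the trivial line bundle on $\Omega$ with the metric $e^{-s\varphi}$. Its Chern form is $s\omega/2\pi$, so $\ell=s\,c_1(K_M)$. Its space of $L^2$ holomorphic sections is $A^2_s(\Omega)$. The Hodge star operator identifies the $L^2$ harmonic $(0,2)$-forms with values in $L_s$ with the $L^2$ holomorphic $2$-forms with values in $L_{-s}$, that is, with $A^2_{1-s}(\Omega)$. The index formula reads
\begin{equation}\label{eq:index}
h^0-h^1+h^2=\frac{c_1^2+c_2}{12}+\frac{s(s-1)}2\,c_1^2
=\frac{c_1^2}{2}\Big(s-\frac12\Big)^2-\frac{c_1^2-2c_2}{24}.
\end{equation}

Suppose that $c_1^2\le2c_2$. Since $c_1^2>0$, the right side of \eqref{eq:index} is positive for every $s>1/2$. So at least one of $A^2_s(\Omega)$ and $A^2_{1-s}(\Omega)$ is nonzero. The second space is contained in the first, and hence $s(\Omega)\le1/2$. By Theorem~\ref{thm:main2}, $\Omega\cong\DD^k\times Z$ with $k\geq1$ and $\Aut(Z)$ discrete. No simply connected Riemann surface has a discrete automorphism group, so $k=2$.

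Conversely, every compact quotient of the bidisc has $c_1^2=2c_2$ by Hirzebruch's proportionality principle. Thus $c_1^2<2c_2$ is impossible, and $c_1^2=2c_2$ holds exactly when $\Omega\cong\DD^2$. \qed

\begin{remark}
For the surfaces of Theorem~\ref{thm:main1}, formula \eqref{eq:index}, Theorem~\ref{thm:main2} and Yau's inequality give
\[
\frac12\le s(\Omega)\le\frac12+\sqrt{\frac{c_1^2-2c_2}{12\,c_1^2}}\le\frac23 .
\]
So the invariant $s(\Omega)$ also detects both symmetric domains: it equals $1/2$ only for the bidisc, and $2/3$ only for the ball.
\end{remark}

\end{document}
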